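\documentclass{amsart}
\usepackage{amssymb,amsmath,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\theoremstyle{definition}
\newtheorem*{definition}{Definition}

\newcommand{\Prob}{{\mathbb P}}
\newcommand{\Exp}{{\mathbb E}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\Half}{{\mathbb H}}
\newcommand{\cHalf}{\overline{\mathbb H}}
\newcommand{\Disk}{{\mathbb D}}
\newcommand{\Left}{{\mathcal L}}
\newcommand{\Right}{{\mathcal R}}
\newcommand{\J}{{\mathcal J}}
\newcommand{\diam}{\operatorname{diam}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\newenvironment{aside}
{\par\bigskip\hrule\medskip\noindent$\clubsuit$ \small\sffamily}
{\par\medskip\hrule\bigskip}

\begin{document}

\title[Uniqueness and continuity of loop erasure]
{Uniqueness and continuity of loop erasure for planar Brownian motion}
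\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a planar Brownian path has exactly one chronological
loop-erasure, and that loop erasure is continuous in the uniform norm at
almost every such path. Consequently, if random planar paths converge to
Brownian motion, then their loop-erasures converge to radial $SLE_2$,
with no Markov assumption.
\end{abstract}

\maketitle

\section{Introduction}

We settle two questions about erasing the loops of a planar Brownian path
in chronological order. Can it be done in more than one way? Can a small
perturbation of the path change the outcome? The expected outcome is the
radial Schramm-Loewner evolution $SLE_2$. This curve was introduced by
Schramm \cite{Schramm}, and Lawler, Schramm and Werner \cite{LSW} showed
that it is the limit of loop-erased random walk. It is simple \cite{RS}
and continuous at its terminal point \cite{LCont}, so it is an arc joining
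a boundary point to an interior point.

A Brownian path has no first loop, so the usual algorithm cannot be run.
One can still say what its output should be. A {\em path} is a continuous
function $w:[0,T]\to\C$.

\begin{definition}
A {\em loop-erasure} of $w$ is a path $x:[0,T]\to\C$ such that:
\begin{itemize}
\item[(a)] $x(0)=w(0)$, $x(T)=w(T)$, and $x$ is constant on every interval
throughout which $x(t)\neq w(t)$;
\item[(b)] if $s<t$ and $x(s)=w(t)$, then $x$ is constant on $[s,t]$.
\end{itemize}
\end{definition}

Thus $x$ waits while $w$ runs through an erased loop. Apart from these
pauses, $x$ is a simple curve in the trace of $w$ along which the time of
the last visit by $w$ increases. This is the definition of Zhan
\cite{Zhan}, written in a convenient parametrization. A polygonal path
becomes a walk on a finite plane graph when vertices are added where it
meets itself, and the usual algorithm then gives a loop-erasure in this
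sense.

Let $W$ be a complex Brownian motion starting at $0$. Zhan proved that
$W$, stopped on leaving a simply connected domain, has at least one
loop-erasure.

\begin{theorem}\label{unique}
With probability one, for every $T>0$ the path $W|_{[0,T]}$ has exactly
one loop-erasure.
\end{theorem}

We denote it by $x^T$. The next theorem says that every approximation
finds it.

\begin{theorem}\label{continuous}
With probability one, there is a countable set
$\J\subset\{T: W(T)\in W[0,T)\}$ such that the following holds for every
$T\in(0,\infty)\setminus\J$. If $w_n:[0,T]\to\C$ are any paths converging
uniformly to $W$, and $x_n$ is any loop-erasure of $w_n$, then
\[ \lim_{n\to\infty}\,\max_{0\le t\le T}|x_n(t)-x^T(t)|=0 . \]
For $T\in\J$ this statement is false.
\end{theorem}

The $w_n$ may be chosen after seeing all of $W$. A fixed time is almost
surely not in $\J$, and the exit time of an open set never is. Let
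$d(w,w')$ be the infimum of the uniform distance between increasing
reparametrizations of $w$ and $w'$.

\begin{theorem}\label{universal}
Let $D\neq\C$ be a simply connected domain containing $0$, and let $\tau$
be the exit time of $W$ from $D$. Suppose $w_n,x_n$ are random paths such
that $x_n$ is a loop-erasure of $w_n$, and $w_n$ converges in law to
$W|_{[0,\tau]}$ with respect to $d$. Then $(w_n,x_n)$ converges in law to
$(W|_{[0,\tau]},x^\tau)$. The reversal of $x^\tau$ is radial $SLE_2$ in
$D$ to $0$, started according to harmonic measure.
\end{theorem}

For simple random walk, the convergence of $x_n$ is the theorem of
\cite{LSW}; we do not use that theorem. Yadin and Yehudayoff \cite{YY}
extended it to irreducible Markov chains on planar graphs that converge
to Brownian motion. Both proofs rest on the Markov property and on
discrete Poisson kernels. Theorem \ref{universal} needs neither a Markov
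property nor a graph. It applies, for example, to the polygon traced by
any centered random walk in $\R^2$ with identity covariance. After a
linear change of coordinates, it also applies to the billiard trajectory
of a periodic Lorentz gas with finite horizon \cite{BuS}, where only the
initial condition is random.

Other earlier work concerns particular couplings of $W$ with $SLE_2$.
Sapozhnikov and Shiraishi \cite{SS} showed that $SLE_2$, together with the
loops of a Brownian loop soup that hit it, has the law of the Brownian
trace. Cai \cite{Cai} showed that the chordal form of this property
characterizes the law of $SLE_2$. Berestycki and Sauzedde \cite{BS}
recovered the parametrized Brownian path from the curve and the loops, and
proved joint convergence of simple random walk and its loop-erasure. By
Theorems \ref{unique} and \ref{universal}, their coupling agrees with
Zhan's. It also follows that the curve is a function of $W$ in this
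coupling, a point raised in \cite{LSW}. Our concern is with the stronger
assertions above. Measurability in one coupling would not exclude other
loop-erasures of the same path, nor other limits along other
approximations. The possibility that decisions about very small loops
affect the large ones is discussed by Werner \cite{Werner}.

\begin{aside}
Uniqueness fails for general paths. Suppose the only double points of $w$
are $w(s_j)=w(t_j)$, where the intervals $[s_j,t_j]$ tend to $0$ and each
one partly overlaps its neighbors and meets no others. One can erase all
the even loops or all the odd loops. Also, Theorem \ref{continuous} is a
planar phenomenon. In $\R^3$ every path is a uniform limit of simple
polygons, and these are their own loop-erasures.
\end{aside}

\subsection{Outline of the paper}

Section \ref{prelim} collects facts about radial $SLE_2$, Brownian motion,
and deterministic paths. Loop-erasures inherit the modulus of continuity
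of the path, so they have subsequential limits. These limits belong to a
class that we call weak erasures. The task is to show that there is only
one.

The main construction is in Section \ref{explore}. We take a Brownian
excursion from the unit circle to the origin. Slightly to the left of its
starting point we grow a half-disk until it touches the path. We then map
out the half-disk and keep the part of the path after the touching time.
This is again an excursion, so the step can be repeated. The resulting
cluster has two properties. Its conformal maps converge to those of radial
$SLE_2$ as the step size goes to zero. For every step size, it lies to the
left of every weak erasure.

In Section \ref{proofs} we do the same on the right. This traps all weak
erasures between two curves that are ordered and have the same law, and so
the curves coincide. Cut times transfer the conclusion to Brownian motion
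on a fixed time interval, and the Markov property extends it to all times.

Several ingredients are borrowed. The restriction property of excursions
is from \cite{Virag,LSWrest}. Growing a cluster by composing independent
conformal maps goes back to Hastings and Levitov \cite{HL}. The identity
\eqref{identity}, which selects $\kappa=2$, is a form of the Poisson
kernel martingale of \cite{LSW}. Deducing pathwise uniqueness from order
and equality in law is a familiar device for one-dimensional stochastic
equations \cite[Chapter IX]{RY}.

\subsection{Notation}

We write $\Disk$ for the unit disk, $\Half$ for the upper half plane, and
$B(z,r)$ for the closed disk of radius $r$ about $z$. A disk is
{\em rational} if its center and radius are. We often use the same symbol
for a path and its trace. Lifts are taken under the covering map
$z\mapsto e^{2iz}$, which sends $\Half$ onto $\Disk\setminus\{0\}$ and has
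period $\pi$.

Suppose a curve $b$ starts at $p\in\R$, otherwise lies in $\Half$, and
tends to infinity. We let $\Left(b)$ and $\Right(b)$ be the components of
$\cHalf\setminus b$ containing $(-\infty,p)$ and $(p,\infty)$,
respectively. They are disjoint. If $b$ is simple, they are the only
components, and every point of $b$ is in the closure of both.

Two paths {\em cross} if there is a $\delta>0$ such that they still
intersect after any perturbations of uniform size less than $\delta$. If
two paths have subpaths that cross, then they cross.

\section{Preliminaries}\label{prelim}

\subsection{Radial $SLE_2$}

We use the normalization of \cite{LCont}. Let $U_t$ be a standard real
Brownian motion, and let $Z_t(z)$ solve the centered Loewner equation
\begin{equation}\label{loewner}
 Z_t(z)=z+\int_0^t\cot Z_s(z)\,ds-U_t .
\end{equation}
Let $\gamma$ be the corresponding radial $SLE_2$ from $1$ to $0$ in
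$\Disk$. With probability one, $\gamma$ is simple,
$\gamma(0,\infty)\subset\Disk\setminus\{0\}$, and $\gamma(t)\to0$ as
$t\to\infty$; see \cite{RS,LBook} and \cite[Theorem 3]{LCont}. Let $\eta$
be the lift of $\gamma$ starting at $0$. Then $Z_t$ maps
$\Half\setminus(\eta[0,t]+\pi\Z)$ conformally onto $\Half$. Let
\[ S(\eta)=\Half\cap\Left(\eta)\cap\Right(\eta-\pi) \]
be the strip between $\eta-\pi$ and $\eta$. It is a lift of the simply
connected domain $\Disk\setminus\gamma[0,\infty]$.

\begin{lemma}\label{contract}
Let $X_t=Z_t(-\pi/2)$. With probability one, $X_t\in(-\pi,0)$ for all $t$,
and for every compact $C\subset S(\eta)$,
\[ \lim_{t\to\infty}\,\max_{z\in C}\frac{|Z_t(z)-X_t|}{|\sin X_t|}=0 . \]
\end{lemma}

\begin{proof}
We have $dX_t=\cot X_t\,dt-dU_t$. By It\^o's formula,
$e^{-t/2}/|\sin X_t|$ is a positive local martingale, so it is almost
surely bounded. In particular, $X_t$ stays in $(-\pi,0)$. Differentiating
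\eqref{loewner} gives
\[ Z_t'(-\pi/2)=\exp\Big\{-\int_0^t\frac{ds}{\sin^2X_s}\Big\}\le e^{-t}. \]
By reflection, every $Z_t$ is univalent on the domain formed by $S(\eta)$,
its complex conjugate, and $(-\pi,0)$. The distortion theorem gives
$|Z_t(z)-X_t|\le c\,e^{-t}$ on $C$, where $c$ depends on $C$ and $\eta$
but not on $t$.
\end{proof}

\subsection{Brownian motion}

\subsubsection{Excursions}

An {\em excursion} from $z\in\cHalf$ is a process $E$ starting at $z$
whose real part is a Brownian motion and whose imaginary part is an
independent three-dimensional Bessel process. Its law $\Prob^z$ depends
continuously on $z$. It is the Doob transform of Brownian motion by
$\Im z$, so $v(E_t)/\Im E_t$ is a local martingale when $v$ is harmonic.

Suppose $K\subset\cHalf$ is closed and has bounded imaginary part, and
$f:\Half\setminus K\to\Half$ is a conformal transformation with $f(z)-z$
bounded. The {\em restriction property} says that for $z\notin K$,
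\begin{equation}\label{restrict}
 \Prob^z\{E\cap K=\emptyset\}=\frac{\Im f(z)}{\Im z},
\end{equation}
and that given this event, $f(E)$ is a time change of an excursion from
$f(z)$. For real $z$ the right side means $f'(z)$. This is proved for
bounded $K$ in \cite{Virag,LSWrest}, and the proof applies unchanged: the
ratio in \eqref{restrict}, evaluated along $E$ until it hits $K$, is a
bounded martingale that converges to the indicator of the event.

For real $u$ and $r<|u|$, taking $f(z)=z+r^2/(z-u)$ shows that an
excursion from $0$ hits $B(u,r)$ with probability $r^2/u^2$. Since
$\sum_j(u+j\pi)^{-2}=\sin^{-2}u$, we get
\begin{equation}\label{hit}
 \Prob^0\big\{(E+\pi\Z)\cap B(u,\delta|\sin u|)\neq\emptyset\big\}
 \le\delta^2,\qquad 0<\delta<1,\quad u\in\R\setminus\pi\Z .
\end{equation}

If $E$ starts at $0$, we call
\[ w(t)=e^{2iE_t},\quad 0\le t<\infty,\qquad w(\infty)=0, \]
the {\em radial excursion}. We regard $[0,\infty]$ as a compact time
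interval. The reversal of $W$ stopped on leaving $\Disk$ is, up to a time
change, a radial excursion rotated by an independent uniform angle. This
standard fact follows from the skew-product representation and Williams'
time reversal theorem \cite[Chapters V and VII]{RY}.

\subsubsection{Crossings and cut times}

\begin{lemma}\label{crossing}
With probability one, for every $\delta>0$ the path $W|_{[0,\delta]}$
crosses every nonconstant path that passes through $W(0)$.
\end{lemma}

\begin{proof}
Fix a polygonal path $\alpha:[1,2]\to\{1<|z|<3\}$ that goes around the
origin and then meets itself transversally. For some $\theta>0$, every
path within $2\theta$ of $\alpha$ separates the two boundary circles of
the annulus. The event that $|2^jW(4^{-j}t)-\alpha(t)|<\theta$ for
$1\le t\le2$ has a positive probability that does not depend on $j$. By
Blumenthal's zero-one law it occurs for infinitely many $j$. For large
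such $j$, the given path joins the two sides of the rescaled annulus, and
so do its small perturbations.
\end{proof}

We call $c\in(0,T)$ a {\em cut time} of $w|_{[0,T]}$ if
\[ w[0,c]\cap w(c,T]=\emptyset=w[0,c)\cap w[c,T]. \]
With probability one, $W|_{[0,1]}$ has a cut time. Indeed, Burdzy
\cite{Burdzy} proved that there is a $c\in(0,1)$ with
$W[0,c)\cap W(c,1]=\emptyset$, and no such $W(c)$ is a double point
\cite{BL}; see also \cite{LCut}. We need the following known refinement,
whose short proof we include.

\begin{lemma}\label{cut}
For each $T>0$, with probability one the cut times of $W|_{[0,T]}$
accumulate at $0$.
\end{lemma}

\begin{proof}
Take $T=1$. Since $W$ does not return to $W(0)$, the cut times of
$W|_{[0,1]}$ and of $W|_{[0,\delta]}$ agree near $0$. Hence the event has
probability zero or one. Suppose it is zero. Using time reversal, we find
$\delta<1/3$ such that, with positive probability, $W|_{[0,1/3]}$ has no
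cut time in $(0,\delta]$ and $W|_{[2/3,1]}$ has none in $[1-\delta,1)$.
Condition on the increments of $W$ in $[0,1/3]$ and in $[2/3,1]$. By Lemma
\ref{crossing}, there is a nonempty open set of values of $W(2/3)-W(1/3)$
for which $W[0,\delta]$ meets $W[1-\delta,1]$. So with positive
probability $W|_{[0,1]}$ has no cut time, a contradiction.
\end{proof}

\subsection{Deterministic lemmas}

\begin{definition}
A {\em weak erasure} of $w:[0,T]\to\C$ is a path $x:[0,T']\to\C$, where
$T'\le T$, that satisfies (a) with $T'$ in place of $T$, and also:
\begin{itemize}
\item[(b$'$)] if $s<t\le T'$ and $x$ is not constant on $[s,t]$, then
$x|_{[0,s]}$ and $w|_{[t,T]}$ do not cross.
\end{itemize}
It is {\em complete} if $T'=T$.
\end{definition}

This notion is preserved by time changes and by homeomorphisms defined on
a neighborhood of the trace. It is also preserved when $T'$ is decreased
to another time at which $x=w$, and when $T$ is decreased to any value
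that is at least $T'$.

By (a), $x(t)$ is the value of $w$ at the last time $t_-\le t$ at which
$x=w$, and also at the first such time $t_+\ge t$. Therefore
\begin{equation}\label{basic}
 x(t)\in w[0,t]\cap w[t,T'],\qquad |x(t)-x(s)|\le\diam w[s,t].
\end{equation}

\begin{lemma}\label{compact}
Suppose $w_n\to w$ uniformly on $[0,T]$ and $x_n$ is a loop-erasure of
$w_n$. Then $(x_n)$ is relatively compact in the uniform norm, and every
limit point is a complete weak erasure of $w$. In particular, every
loop-erasure is a complete weak erasure, and every path has a complete
weak erasure.
\end{lemma}

\begin{proof}
Compactness follows from \eqref{basic}. Suppose $x_n\to x$. If $x\neq w$
throughout a compact interval, then $x_n\ne w_n$ there for large $n$. So
$x_n$, and hence $x$, is constant there. This gives (a). If $x$ is not
constant on $[s,t]$, then neither is $x_n$ for large $n$, and (b) gives
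$x_n[0,s]\cap w_n[t,T]=\emptyset$. This gives (b$'$). For the last
sentence, take $w_n=w$ or take $w_n$ polygonal.
\end{proof}

\begin{lemma}\label{glue}
Suppose $c$ is a cut time of $w|_{[0,T]}$, $0\le\lambda<c$, and
$x:[0,T']\to\C$ is a weak erasure with $T'\ge c$. Then $x(c)=w(c)$, and
some weak erasure of $w|_{[\lambda,T]}$ agrees with $x$ on $[c,T']$.
\end{lemma}

\begin{proof}
The first assertion follows from \eqref{basic}. Let $y$ consist of a
complete weak erasure of $w|_{[\lambda,c]}$ followed by $x|_{[c,T']}$.
Then (a) holds. To check (b$'$) we may shrink $[s,t]$, so we may assume
that $t<c$ or $s>c$. If $t<c$, then $y|_{[\lambda,s]}$ does not cross
$w|_{[t,c]}$. It lies in $w[\lambda,s]$, so it is at positive distance
from $w[c,T]$. If $s>c$, then $y|_{[c,s]}$ does not cross $w|_{[t,T]}$,
and $y[\lambda,c]$ is at positive distance from $w[t,T]$. In either case,
small perturbations that separate the two subpaths extend to small
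perturbations that separate $y|_{[\lambda,s]}$ from $w|_{[t,T]}$.
\end{proof}

\section{Exploring the excursion from the left}\label{explore}

In this section $E$ is an excursion from $0$, $w=e^{2iE}$, and
$0<\epsilon<1/10$.

\subsection{One step}

For $0\le r\le\epsilon$, let
\[ K_r=\{z\in\cHalf: |\tan(z+\epsilon)|\le\tan r\}. \]
Its component $K_r^0$ containing $-\epsilon$ is nearly a half-disk of
radius $r$. The other components are the translates of $K_r^0$ by
$\pi\Z$. The function $\tan(z+\epsilon)$ maps $\Half/\pi\Z$ conformally
onto $\Half\setminus\{i\}$ and takes $K_r$ to an exact half-disk. Hence
the formula
\begin{equation}\label{map}
 \tan(f_r(z)+\epsilon)=
 \frac{\tan(z+\epsilon)+\tan^2r\,\cot(z+\epsilon)}{1-\tan^2r}
\end{equation}
defines a conformal transformation $f_r:\Half\setminus K_r\to\Half$ with
$f_r(z+\pi)=f_r(z)+\pi$ and
\begin{equation}\label{infinity}
 f_r(z)=z-ic_r+O(e^{-2\Im z})\quad(\Im z\to\infty),\qquad
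 c_r=-\tfrac12\log\cos2r .
\end{equation}
It extends to a homeomorphism of the closures, and it takes the curved
part of $\partial K_r^0$ onto $[-\epsilon-2r,-\epsilon+2r]$. Note that
$c_r=r^2+O(r^4)$. Expanding \eqref{map} gives
\begin{equation}\label{euler}
 f_r(z)=z+c_r\cot z+O(\epsilon^3),
\end{equation}
uniformly for $r\le\epsilon$ and $z$ in a compact subset of $\Half$.

Let $R$ be the least $r$ such that $E$ hits $K_r$, and let $\sigma$ be the
first time that $E$ hits $K_R$. Let $\hat E$ be the translate of
$E|_{[\sigma,\infty)}$ by a multiple of $\pi$ whose initial point $y$ lies
in $K_R^0$. Define
\[ \xi=f_R(y),\qquad E'=f_R(\hat E)-\xi . \]

\begin{lemma}\label{step}
The following hold.
\begin{itemize}
\item[(i)] With probability one $0<R<\epsilon$. The law of $y$ is
absolutely continuous with respect to area.
\item[(ii)] Up to a time change, $E'$ is an excursion from $0$ that is
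independent of $E|_{[0,\sigma]}$.
\item[(iii)] We have $|\xi|\le3\epsilon$. As $\epsilon\to0$,
\[ \mu:=\Exp[c_R]\sim\epsilon^2/2,\qquad \Exp[\xi]=O(\epsilon^3),\qquad
 \Exp[\xi^2]=\mu+O(\epsilon^3). \]
\end{itemize}
\end{lemma}

\begin{proof}
(i) By \eqref{restrict} and \eqref{map}, for $r<\epsilon$,
\begin{equation}\label{lawR}
 \Prob\{R>r\}=f_r'(0)=
 \Big(1-\frac{\tan^2r}{\tan^2\epsilon}\Big)\,[1+O(\epsilon^2)].
\end{equation}
This equals $1$ at $r=0$, where $f_r$ is the identity, and it tends to $0$
as $r\uparrow\epsilon$. So $0<R<\epsilon$, which implies $\sigma>0$ and
$y\in\Half$.

Let $z\in\Half\cap\partial K^0_{r_0}$ with $0<r_0<\epsilon$. The constants
in this paragraph depend on $\epsilon$ and are locally uniform in $z$. For
small $\delta$, choose $r=r_0-O(\delta)$ so that $B(z,\delta)$ misses
$K_r$. If $y\in B(z,\delta)$, then $E$ avoids $K_r$ and hits
$B(z,\delta)+\pi\Z$. The set $f_r(B(z,\delta))$ is within $O(\delta)$ of a
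real point whose distance from $f_r(0)+\pi\Z$ is bounded below. The
restriction property and \eqref{hit} give
$\Prob\{y\in B(z,\delta)\}=O(\delta^2)$. This proves absolute continuity.

(ii) Fix $n$ and let $r_j=j2^{-n}\epsilon$. Let $\tau_j$ be the hitting
time of $K_{r_j}$, and define $J$ by $r_{J-1}<R\le r_J$. Put
\[ R_n=r_{J-1},\qquad \sigma_n=\tau_J,\qquad z_n=f_{R_n}(E_{\sigma_n}). \]
The event $\{J=j\}$ says that $\tau_j<\infty$ and that $E$ avoids
$K_{r_{j-1}}$ after time $\tau_j$. Use the strong Markov property at
$\tau_j$ and then the restriction property. We see that, given
$E|_{[0,\sigma_n]}$, the curve $f_{R_n}(E|_{[\sigma_n,\infty)})$ has law
$\Prob^{z_n}$ up to a time change.

As $n\to\infty$ we have $R_n\to R$, $\sigma_n\uparrow\sigma$, and
$z_n\to f_R(E_\sigma)\in\xi+\pi\Z$. By \eqref{map}, the projections of
these curves to $\overline\Disk$ converge with respect to $d$ to the
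projection of $f_R(E|_{[\sigma,\infty)})$. Since $\Prob^z$ is continuous
in $z$, the last curve has conditional law $\Prob^{f_R(E_\sigma)}$ given
$E|_{[0,\sigma]}$, up to a time change. Translating it to start at $0$
gives (ii).

(iii) The bound on $\xi$ follows from $|\xi+\epsilon|\le2R$. By
\eqref{lawR}, $(R/\epsilon)^2$ is asymptotically uniform on $[0,1]$, which
gives the asymptotics of $\mu$. For the moments of $\xi$ it suffices to
prove that
\begin{equation}\label{identity}
 \Exp\big[e^{2c_R-2i\xi}\big]=1,
\end{equation}
because the integrand is $1+2c_R-2i\xi-2\xi^2+O(\epsilon^3)$. Let
\[ \varphi(z)=\frac{e^{-2iz}-e^{-2i\bar z}}{4\Im z},\qquad
 N_r(z)=e^{2c_r}\,\varphi(f_r(z))\,\frac{\Im f_r(z)}{\Im z}. \]
The function $\varphi$ has period $\pi$ and extends continuously to $\R$
with $\varphi(u)=e^{-2iu}$. The function $N_r(z)\Im z$ is harmonic in
$\Half\setminus K_r$ and vanishes on the boundary. Also, $N_r$ is bounded
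where $\Im z$ is bounded. By \eqref{infinity},
$N_r(z)-e^{-2iz}/(4\Im z)\to0$ as $\Im z\to\infty$.

It follows that for $1\le j<2^n$, the process
$(N_{r_{j-1}}-N_{r_j})(E_{t\wedge\tau_j})$ is a bounded martingale that
tends to $0$ on $\{\tau_j=\infty\}$. Using \eqref{restrict} for the second
equality, we get
\begin{align*}
 N_{r_{j-1}}(0)-N_{r_j}(0)
 &=\Exp\big[N_{r_{j-1}}(E_{\tau_j});\,\tau_j<\infty\big]\\
 &=\Exp\big[e^{2c_{R_n}}\varphi(z_n);\,J=j\big].
\end{align*}
Sum over $1\le j<2^n$ and let $n\to\infty$. We have $N_0(0)=1$, and
$N_r(0)\to0$ as $r\uparrow\epsilon$ by \eqref{lawR}. Bounded convergence
gives \eqref{identity}.
\end{proof}

\begin{aside}
The half-disk is always placed on the left, and yet the mean displacement
$\Exp[\xi]$ is negligible. The path tends to touch the side of the
half-disk that faces its starting point, and this makes up for the offset.
\end{aside}

\subsection{Iteration}

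Let $E^0=E$, $\sigma_0=0$, and $E^k=(E^{k-1})'$. We keep the time
parameter of $E$, so $E^k$ is defined on an interval $[\sigma_k,\infty)$.
Let $R_k,\xi_k$ be the radius and displacement in the $k$th step. By Lemma
\ref{step}, the pairs $(R_k,\xi_k)$ are independent and identically
distributed. Up to a time change, $E^k$ is an excursion from $0$ that is
independent of the first $k$ pairs and of the set $E[0,\sigma_k]$.

Let
\[ G_k=(f_{R_k}-\xi_k)\circ\cdots\circ(f_{R_1}-\xi_1). \]
This maps a domain $H_k\subset\Half$ conformally onto $\Half$. Its inverse
$\Phi_k$ extends to a homeomorphism of $\cHalf$ onto $\overline{H_k}$ that
commutes with translation by $\pi$. By construction,
\begin{equation}\label{future}
 w(t)=\exp\{2i\,\Phi_k(E^k_t)\},\qquad t\ge\sigma_k .
\end{equation}
Moreover, with probability one,
\begin{equation}\label{fresh}
 w(\sigma_k)\notin w[0,\sigma_k)\quad\text{for all }k\ge1 .
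\end{equation}
For times in $[\sigma_{k-1},\sigma_k)$ this follows from the definition of
$\sigma_k$. For earlier times it follows from Lemma \ref{step}(i), since
$G_{k-1}\big(H_{k-1}\cap(E[0,\sigma_{k-1}]+\pi\Z)\big)$ has zero area and
is independent of the $k$th step.

Define
\[ U^\epsilon_t=\sum_{k\le t/\mu}\xi_k,\qquad
 A^\epsilon_t=\sum_{k\le t/\mu}c_{R_k}. \]

\begin{lemma}\label{limit}
As $\epsilon\to0$, the process $(U^\epsilon_t,A^\epsilon_t)$ converges in
law to $(U_t,t)$, where $U$ is a standard Brownian motion. Suppose that
along some sequence the convergence holds almost surely, locally uniformly
in $t$. Then with probability one, for every $t$ and every compact subset
$C$ of $\Half\setminus(\eta[0,t]+\pi\Z)$, the maps
$G_{\lfloor t/\mu\rfloor}$ are eventually defined on $C$ and converge
uniformly there to $Z_t$.
\end{lemma}

\begin{proof}
The first assertion follows from Lemma \ref{step}(iii), the invariance
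principle for triangular arrays, and the law of large numbers. For the
second, \eqref{euler} gives
\[ G_k(z)=z+\sum_{j\le k}c_{R_j}\cot G_{j-1}(z)-\sum_{j\le k}\xi_j
 +O(k\epsilon^3), \]
as long as the iterates stay in a fixed compact neighborhood in $\Half$ of
$\{Z_s(z): s\le t,\ z\in C\}$. For $k\le t/\mu$ the error is
$O(\epsilon)$. This is an Euler scheme for \eqref{loewner} with time steps
$c_{R_j}=O(\epsilon^2)$, and $\cot$ is Lipschitz on the neighborhood. By
Gronwall's inequality the iterates remain in the neighborhood for small
$\epsilon$ and converge uniformly.
\end{proof}

\subsection{The barrier}

Let $V_k$ be the component of $\cHalf\setminus(E^k+\pi\Z)$ that contains
$(-\pi,0)$. If $x$ is a weak erasure of $w$, then $x(t)\ne0$ for finite
$t$ by \eqref{basic}. We write $\tilde x$ for its lift with
$\tilde x(0)=0$.

\begin{proposition}\label{barrier}
With probability one, for every weak erasure $x$ of $w$ and every
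$k\ge0$,
\begin{equation}\label{avoid}
 \tilde x\cap\Phi_k\big((-\infty,0)\cup V_k\big)=\emptyset .
\end{equation}
\end{proposition}

\begin{proof}
Given the almost sure properties already established, the argument is
deterministic. A complete weak erasure agrees with $w$ at arbitrarily
large finite times, so we may assume that $x$ is defined on a finite
interval.

Suppose first that $s>\sigma_k$. By \eqref{basic} and \eqref{future},
$\tilde x(s)$ lies in $\Phi_k(E^k(\sigma_k,\infty)+\pi\Z)$. This set is
disjoint from the one in \eqref{avoid}, because $\Phi_k$ is injective and
$E^k(\sigma_k,\infty)\subset\Half$. So only times $s\le\sigma_k$ need to
be considered. In particular, \eqref{avoid} holds for $k=0$.

Assume \eqref{avoid} for $k-1$, and write $\Phi=\Phi_{k-1}$. Let $y$ and
$\hat E$ be the touching point and the translated path in the step applied
to $E^{k-1}$. Let $\ell$ be the arc in $K^0_{R_k}$ from $-\epsilon$ to $y$
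that $\tan(z+\epsilon)$ maps to a radius of the half-disk. Let $b$ be
$\ell$ followed by $\hat E$. The set
\[ f_{R_k}^{-1}\big(\xi_k+((-\infty,0)\cup V_k)\big) \]
is connected and contains points of $(-\infty,-\epsilon)$. It misses
$\hat E$, which is the preimage of $\xi_k+E^k$. It misses
$\ell\setminus\{y\}$, which lies outside the range of $f_{R_k}^{-1}$.
Hence it is contained in $\Left(b)$. Its image under $\Phi$ is the set in
\eqref{avoid}. By the induction hypothesis $\tilde x$ misses
$\Phi((-\infty,0))$. It therefore suffices to show that, up to time
$\sigma_k$, the path $\tilde x$ misses the open set
\[ O=\Phi(\Half\cap\Left(b)). \]

Suppose not, and let $t\le\sigma_k$ be the time of the first visit of
$\tilde x$ to some chosen point of $O$. Then $t>0$. Choose $s<t$ so close
to $t$ that $z:=\tilde x(s)\in O$. Since $x$ is not constant on $[s,t]$,
(b$'$) shows that
\begin{equation}\label{nocross}
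 x|_{[0,s]}\text{ and }w|_{[\sigma_k,\infty]}\text{ do not cross.}
\end{equation}
We also claim that
\begin{equation}\label{lower}
 \tilde x[0,s]\text{ is at positive distance from }
 \Phi\big((-\infty,-\epsilon]\cup\ell\big).
\end{equation}
Indeed, $K_r^0\subset V_{k-1}$ for $r<R_k$, so
$\ell\setminus\{y\}\subset V_{k-1}$. By the induction hypothesis, the only
point of this closed set that $\tilde x$ could visit is $\Phi(y)$. That
point is a lift of $w(\sigma_k)$. It is excluded by \eqref{fresh}, because
$x[0,s]\subset w[0,s]$ and $s<\sigma_k$.

Let $\beta$ be a path in $\Phi(\Left(b))$ from $z$ to
$\Phi((-\infty,-\epsilon))$. Let $\tilde w=\Phi(\hat E)$, which is a lift
of $w|_{[\sigma_k,\infty)}$ lying in $H_{k-1}$. Choose $t_0$ such that
$\Im\tilde w(t_0)$ exceeds by at least $1$ the imaginary part of every
point of $\tilde x[0,s]$, of $\beta$, and of $\cHalf\setminus H_{k-1}$. By
\eqref{nocross}, there are disjoint paths $x^*,w^*$ arbitrarily close to
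$\tilde x|_{[0,s]}$ and $\tilde w|_{[\sigma_k,t_0]}$. Form a curve from
four pieces: the arc $\Phi(\ell)$, the short segment from $\Phi(y)$ to the
initial point of $w^*$, the path $w^*$, and the upward vertical ray from
its endpoint.

If the perturbations are small enough, this curve lies in $H_{k-1}$ except
for its initial point, and it misses $\beta$. So it has the form
$\Phi(b^*)$, where $b^*$ goes from $-\epsilon$ to infinity in $\Half$, and
\[ z\in O^*:=\Phi(\Half\cap\Left(b^*)). \]
The set $O^*$ is open and does not contain $0$. Its boundary is contained
in $\Phi((-\infty,-\epsilon]\cup b^*)$.

Now extend $x^*$ by two short segments to a path from $0$ to $z$. For
small perturbations, \eqref{lower} shows that this path misses
$\Phi((-\infty,-\epsilon]\cup\ell)$ and the short segment at $\Phi(y)$. It
misses the vertical ray by the choice of $t_0$. It misses $w^*$ because
$x^*$ does, and because $0$ and $z$ are at positive distance from
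$\tilde w$. We have joined $0\notin O^*$ to $z\in O^*$ without meeting
$\partial O^*$, which is impossible.
\end{proof}

\section{Proofs of main results}\label{proofs}

\subsection{The radial excursion}

\begin{proposition}\label{radial}
With probability one, there is a simple arc from $1$ to $0$ that contains
every weak erasure of the radial excursion $w$. It is the trace of every
complete weak erasure, and it has the law of the radial $SLE_2$ trace.
\end{proposition}

\begin{proof}
Apply the construction of Section \ref{explore} to $E$ and also to its
mirror image $-\overline E$. Choose $\epsilon_n\to0$ along which $E$ and
the two pairs $(U^{\epsilon_n},A^{\epsilon_n})$ converge jointly in law.
By Skorokhod's theorem, we can find excursions $E^{(n)}$ converging almost
surely to $E$ such that the processes built from $E^{(n)}$ with step size
$\epsilon_n$ also converge almost surely. Let $U$ and $U^*$ be the two
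limiting Brownian motions. Let $\eta^-$ be the lifted $SLE_2$ driven by
$U$, and let $\eta^+$ be the mirror image of the one driven by $U^*$. By
symmetry, $\eta^-$ and $\eta^+$ have the same law.

We first show that almost surely no lifted weak erasure of $w$ meets
$S(\eta^-)$. Fix a closed rational disk $C\subset\Half$. Let $\mathcal A$
be the set of excursions for which $C\subset\Phi_k(V_k)$ for some $k$ and
some step size in the sequence $(\epsilon_n)$. All the $E^{(n)}$ have the
same law as $E$. Approximating $1_{\mathcal A}$ in $L^1$ by bounded
continuous functions, we see that
\begin{equation}\label{stable}
 1_{\mathcal A}(E^{(n)})\to1_{\mathcal A}(E)\quad\text{in probability.}
\end{equation}

Fix $t>0$ and $0<\delta<1$. In the construction from $E^{(n)}$ with step
size $\epsilon_n$, put $k=\lfloor t/\mu\rfloor$. Let $\mathcal B_n$ be the
event that $C\subset H_k$ and $G_k(C)\subset B(u,\delta|\sin u|)$ for some
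$u\in(-\pi,0)$. This event depends only on the first $k$ steps. If
$E^k+\pi\Z$ misses that disk, then $G_k(C)\subset V_k$. So \eqref{hit}
gives
\[ \Prob\big(\mathcal B_n\cap\{E^{(n)}\notin\mathcal A\}\big)\le\delta^2 . \]
By Lemma \ref{limit} and \eqref{stable},
\[ \Prob\big\{C\subset S(\eta^-),\
 Z_t(C)\subset B(X_t,\tfrac\delta2|\sin X_t|),\
 E\notin\mathcal A\big\}\le\delta^2 . \]
Let $t\to\infty$ using Lemma \ref{contract}, and then let $\delta\to0$. We
find that almost surely $C\subset S(\eta^-)$ implies $E\in\mathcal A$.
Since the rational disks contained in $S(\eta^-)$ cover it, Proposition
\ref{barrier} proves the assertion.

A lifted weak erasure $\tilde x$ starts on $\eta^-$ and is in $\Half$ at
all positive times. To enter $\Left(\eta^-)$ it would have to pass through
$S(\eta^-)$. Together with the mirror image statement, this shows that
with probability one,
\begin{equation}\label{trap}
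 \tilde x\cap\big(\Left(\eta^-)\cup\Right(\eta^+)\big)=\emptyset
 \quad\text{for every weak erasure }x .
\end{equation}

By Lemma \ref{compact} there is a complete weak erasure. Its lift goes
from $0$ to infinity, so it separates the two real half-lines. Hence
\eqref{trap} implies $\Left(\eta^-)\cap\Right(\eta^+)=\emptyset$. Since
$\Left(\eta^-)$ is relatively open and $\eta^+$ lies in the closure of
$\Right(\eta^+)$, we get
\[ \Left(\eta^-)\subset\Left(\eta^+). \]
These two sets have the same law, so almost surely they contain the same
rational points. Each is the relative interior of its closure, so they are
equal. Therefore $\eta^-$ and $\eta^+$ have the same trace, and by
\eqref{trap} this trace contains every $\tilde x$.

Projecting to the disk and adding the origin gives the required arc. A
complete weak erasure is connected and contains both endpoints of the arc,
so it covers the arc. In particular, the arc is determined by $w$.
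\end{proof}

\subsection{Brownian motion up to a fixed time}

\begin{proposition}\label{fixed}
For each $T>0$, with probability one there is a simple arc $\Gamma_T$ from
$W(0)$ to $W(T)$ that contains every weak erasure of $W|_{[0,T]}$.
\end{proposition}

\begin{proof}
The process $W^*(t)=W(T-t)-W(T)$ is a Brownian motion, which we continue
independently after time $T$. Let $Q$ be a closed rational disk not
containing $0$. A M\"obius transformation takes the complement of $Q$ in
the sphere to $\Disk$ and fixes $0$. By conformal invariance and time
reversal, it takes the reversal of $W^*$ stopped on hitting $Q$ to a
rotated radial excursion, up to a time change. By Proposition
\ref{radial}, almost surely for every $Q$, all weak erasures of this
reversed path lie in one simple arc joining its endpoints.

Let $c$ be a cut time of $W|_{[0,T]}$. Choose $Q$ containing $W^*(T)$ and
so small that $Q+W(T)$ misses $W[c,T]$. Let $\lambda<c$ be the last time
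in $[0,T]$ at which $W$ is in $Q+W(T)$. By the previous paragraph, all
weak erasures of $W|_{[\lambda,T]}$ lie in one simple arc from
$W(\lambda)$ to $W(T)$. This arc is covered by a complete weak erasure, so
it is contained in $W[\lambda,T]$. Removing $W(c)$ disconnects
$W[\lambda,c)$ from $W(c,T]$. Hence the arc passes through $W(c)$, and its
intersection with $W[c,T]$ is its subarc $\Gamma^c$ from $W(c)$ to $W(T)$.

By Lemma \ref{glue} and \eqref{basic}, every weak erasure of $W|_{[0,T]}$
lies in $\Gamma^c$ from time $c$ on. If $x$ is complete, then
$x[c,T]=\Gamma^c$. By Lemma \ref{cut} we can let $c$ decrease to $0$
through cut times. The arcs $\Gamma^c$ increase, they share the endpoint
$W(T)$, and none contains $W(0)$. For $c'<c$ we have
$\Gamma^{c'}\setminus\Gamma^c\subset W[0,c]$. So their union together with
$W(0)$ is a simple arc, and it has the required property.
\end{proof}

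By Lemma \ref{compact}, $\Gamma_T$ is the Hausdorff limit of the
loop-erasures of polygonal interpolations of $W|_{[0,T]}$. In particular,
it is measurable with respect to $W|_{[0,T]}$.

\subsection{Proofs of Theorems \ref{unique} and \ref{continuous}}

In this subsection $q$ always denotes a positive rational number. For each
closed rational disk $Q$, define the stopping time
\[ \tau_{q,Q}=\inf\{t\ge q: W(t)\in\Gamma_q\cap Q\}. \]
With probability one, Proposition \ref{fixed} holds at every time $q$, and
Lemma \ref{crossing} holds for the path after every finite $\tau_{q,Q}$.
The rest of the argument is deterministic.

Order the points of $\Gamma_q$ from $W(0)$ to $W(q)$. For $T\ge q$, let
\[ m_q(T)=\min\big(\Gamma_q\cap W[q,T]\big). \]
This is nonincreasing in $T$, and by compactness it is right continuous.
Let $\J$ be the set of $T$ such that $m_q(T)\ne m_q(T-)$ for some $q<T$.
Then $\J$ is countable. For such $T$ and $q$, the point $m_q(T)$ is in
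$W[q,T]$ but not in $W[q,T)$. Hence $W(T)=m_q(T)\in W[0,q]$, as required
in Theorem \ref{continuous}.

Let $T>0$, and let $x$ be a complete weak erasure of $W|_{[0,T]}$.

\begin{itemize}
\item {\bf Claim 1.} For every $q<T$ we have $x[0,q]\subset\Gamma_q$ and
\[ m_q(T)\le x(q)\le\max x[0,q]\le m_q(T-). \]
\end{itemize}

Let $a$ be the last time in $[0,q]$ at which $x=W$. Then $x|_{[0,a]}$ is a
weak erasure of $W|_{[0,q]}$, and $x$ is constant on $[a,q]$. So
$x[0,q]\subset\Gamma_q$. The first inequality holds because
$x(q)\in W[q,T]$.

Suppose the last inequality fails. Then $W[q,T)$ contains a point
$p\in\Gamma_q$ with $p<\max x[0,q]$. Let $t\le q$ be the first time that
$x$ attains this maximum, and choose $s<t$ with $x(s)>p$. The set $x[0,s]$
is a nondegenerate arc containing a neighborhood of $p$ in $\Gamma_q$.
Choose $Q$ containing $p$ with $\Gamma_q\cap Q\subset x[0,s]$. Then
$t\le\tau_{q,Q}<T$ and $W(\tau_{q,Q})\in x[0,s]$. By Lemma \ref{crossing},
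$W|_{[t,T]}$ crosses $x|_{[0,s]}$. Since $x$ is not constant on $[s,t]$,
this contradicts (b$'$).

\begin{itemize}
\item {\bf Claim 2.} The path $x$ is a loop-erasure if and only if
\begin{equation}\label{formula}
 x(q)=\max x[0,q]=m_q(T)\quad\text{for every }q<T .
\end{equation}
\end{itemize}

Suppose $x$ is a loop-erasure. By Claim 1, there is a first time $s\le q$
at which $x(s)=m_q(T)$, and $x<m_q(T)$ before that time. Since
$m_q(T)\in W[q,T]$, (b) shows that $x$ is constant on $[s,q]$. This gives
\eqref{formula}.

Conversely, assume \eqref{formula}, and suppose $x(s)=W(t)$ with $s<t$.
For $s<q<t$ we have $x(s)\in\Gamma_q\cap W[q,T]$, and so
\[ m_q(T)\le x(s)\le\max x[0,q]=x(q)=m_q(T). \]
Thus $x(q)=x(s)$ for all such $q$, and $x$ is constant on $[s,t]$.

\begin{proof}[Proof of Theorem \ref{unique}]
Uniqueness follows from \eqref{formula}. If $T\notin\J$, the two claims
show that every complete weak erasure is a loop-erasure, and one exists by
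Lemma \ref{compact}.

For $T\in\J$, choose $T_n\notin\J$ decreasing to $T$. Apply Lemma
\ref{compact} to the paths $w_n(t)=W(tT_n/T)$ and use the equicontinuity
in \eqref{basic}. We find that a subsequence of $x^{T_n}$ converges
uniformly on $[0,T]$ to a complete weak erasure $x$ of $W|_{[0,T]}$. Since
$m_q$ is right continuous, \eqref{formula} passes to the limit. By Claim
2, $x$ is a loop-erasure.
\end{proof}

\begin{proof}[Proof of Theorem \ref{continuous}]
If $T\notin\J$, we have just seen that $x^T$ is the only complete weak
erasure of $W|_{[0,T]}$. Lemma \ref{compact} then gives $x_n\to x^T$.

If $T\in\J$, choose $q<T$ with $m_q(T)\ne m_q(T-)$. Let $T_n\uparrow T$
and $w_n(t)=W(tT_n/T)$. Then $w_n\to W$ uniformly on $[0,T]$. By
\eqref{basic} and \eqref{formula}, the loop-erasures $x_n$ of $w_n$
satisfy $x_n(q)\to m_q(T-)\ne x^T(q)$.
\end{proof}

\subsection{Proof of Theorem \ref{universal}}

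By Skorokhod's theorem we can realize the pairs $(w_n,x_n)$ and $W$ on one
space so that $d(w_n,W|_{[0,\tau]})\to0$ almost surely. Reparametrize
$w_n$ so that the convergence is uniform, and reparametrize $x_n$ in the
same way. Since $W(\tau)\notin W[0,\tau)$, we have $\tau\notin\J$. Theorem
\ref{continuous} gives $d(x_n,x^\tau)\to0$.

It remains to identify the law of $x^\tau$. First let $D=\Disk$. Take
$w_n$ to be simple random walk on $n^{-1}\Z^2$, linearly interpolated and
stopped at its first vertex outside $\Disk$. By Donsker's theorem we can
couple it with $W$ as above. The trace of its loop-erasure converges in
the Hausdorff metric to the trace of $x^\tau$. The reversed walks converge
to a uniformly rotated radial excursion. By Lemma \ref{compact} and
Proposition \ref{radial}, the traces of their loop-erasures converge to a
uniformly rotated radial $SLE_2$. For each $n$ the two discrete traces
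have the same law, by the reversibility of loop-erased random walk
\cite[Section 7.2]{LInt}. So the two limits have the same law. Both are
simple arcs with one endpoint at $0$, and such an arc is determined up to
parametrization by its trace.

For general $D$, let $F:\Disk\to D$ be a conformal transformation with
$F(0)=0$. Let $W^\circ$ be a Brownian motion from $0$, stopped at its exit
time $\tau^\circ$ from $\Disk$, and let $x$ be its loop-erasure. The path
$F\circ W^\circ$ is a time change of Brownian motion run until it leaves
$D$. In particular, it extends continuously to $\tau^\circ$. By
\eqref{basic}, $x(t)\in W^\circ[t,\tau^\circ)$ for $t<\tau^\circ$. Hence
$F\circ x$ extends continuously with the same endpoint, and it satisfies
(a) and (b) for $F\circ W^\circ$. By Theorem \ref{unique} it is the
loop-erasure of that path. Since radial $SLE_2$ in $D$ is by definition
the image under $F$ of radial $SLE_2$ in $\Disk$, the proof is complete.
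\qed

\begin{aside}
The proof gives no rate of convergence in Theorem \ref{continuous}. Also,
Theorem \ref{unique} treats all terminal times at once but keeps the
initial time fixed. We make no claim about $W|_{[s,T]}$ for exceptional
$s$.
\end{aside}

\end{document}
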